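\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\girth}{\mathsf{g}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\artanh}{artanh}

\title{A Computational Phase Transition for the Quantum Ising Model\\ on Large-Girth Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

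\begin{document}
\maketitle

\begin{abstract}
For classical two-spin systems of maximum degree $\Delta$, approximate counting becomes hard exactly at the phase transition on the $\Delta$-regular tree. It is natural to ask whether a \emph{quantum} critical point can play the same role. We answer this for the transverse-field Ising model with couplings of arbitrary sign on graphs of large constant girth.

For every $\Delta\ge3$ and every temperature, including zero, we prove the following:
\begin{itemize}
\item[(1)] Throughout the paramagnetic phase of the quantum Ising model on the tree, a classical randomized algorithm approximates the partition function in polynomial time, for any longitudinal fields. At zero temperature the same holds for the ground energy, and the Hamiltonian has a constant spectral gap.
\item[(2)] On the other side of the critical curve, however large the girth, these quantities cannot be efficiently approximated even to extensive accuracy unless $\mathsf{NP}=\mathsf{RP}$.
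\end{itemize}
The algorithm is path-integral Monte Carlo. Its analysis runs the local coupling of Chen, Liu, Mani and Moitra, devised for graph colorings, in space and imaginary time.
\end{abstract}

\section{Introduction}

A central achievement of approximate counting is the discovery of \emph{computational phase transitions}. Consider the classical Ising model at inverse temperature $\beta$, with couplings of absolute value at most $J$, on graphs of maximum degree $\Delta$. Its partition function can be approximated efficiently if $(\Delta-1)\tanh(\beta J)<1$ \cite{Wei06,ZLB11}, and doing so is NP-hard if $(\Delta-1)\tanh(\beta J)>1$ \cite{Sly10,SS14,GSV16}. The dividing line is the critical point of the model on the $\Delta$-regular tree $\mathbb T_\Delta$.

The connection between physical transitions and the complexity of quantum partition functions has been pursued in \cite{HMS20,MH21}, among other works. The basic test case is the \emph{transverse-field Ising model}. It has a qubit at each of the $n$ vertices of a graph $G=(V,E)$, and Hamiltonian
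\[
H=-\sum_{uv\in E}J_{uv}Z_uZ_v-\sum_{v\in V}h_vZ_v-\sum_{v\in V}\Gamma_vX_v,
\]
where $X_v,Z_v$ are Pauli operators. For $J,\Gamma>0$, let $\mathcal H(\Delta,\girth,J,\Gamma)$ be the class of such Hamiltonians in which $G$ has maximum degree at most $\Delta$ and girth at least $\girth$, all $|J_{uv}|\le J$, and all $\Gamma_v\ge\Gamma$. The signs of the couplings and the fields $h_v$ are arbitrary, so the class includes antiferromagnets and quantum spin glasses. We write $\lambda_0(H)$ for the ground energy and $\|H\|_1$ for the sum of the absolute values of the coefficients.

This model has a phase transition on the tree even at zero temperature, where it is driven by quantum fluctuations alone. We locate it by the divergence of the susceptibility.

\begin{defn}[Phases on the tree]
Let $B_r$ be the ball of radius $r$ around a vertex $o$ of $\mathbb T_\Delta$, with $J_{uv}\equiv J$, $\Gamma_v\equiv\Gamma$ and $h_v\equiv h$. For $\beta\in(0,\infty]$ put
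\[
\chi_\beta(J,\Gamma)=\sup_r\ \frac{\partial}{\partial h}\av{Z_o}_{B_r}\Big|_{h=0},
\]
where the expectation is in the Gibbs state, or in the ground state if $\beta=\infty$. We call $(J,\Gamma)$ \emph{subcritical} if $\chi_\beta(J,\Gamma)<\infty$, and \emph{supercritical} if $\chi_\beta(J',\Gamma')=\infty$ for some $J'<J$ and $\Gamma'>\Gamma$.
\end{defn}

By Griffiths' inequalities, $\chi_\beta$ increases with $J$ and decreases with $\Gamma$. Hence each curve $s\mapsto(Je^s,\Gamma e^{-s})$ has at most one point that is neither subcritical nor supercritical. These points form the \emph{critical curve}. At $\beta=\infty$ only the ratio $\Gamma/J$ matters, and the phases are $\Gamma/J>\Gamma_c(\Delta)$ and $\Gamma/J<\Gamma_c(\Delta)$ for a single quantum critical point $\Gamma_c(\Delta)$. Numerically, $\Gamma_c(3)\approx2.23$ \cite{KRSZ08}.

\begin{ques}\label{q:main}
Is the critical curve of the quantum Ising model on $\mathbb T_\Delta$ the boundary between tractable and intractable instances?
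\end{ques}

We show that it is, on graphs of large constant girth, for all degrees and all temperatures. We are not aware of an earlier result that identifies a computational threshold with a quantum critical point.

\subsection{Algorithms in the paramagnetic phase}

For ferromagnetic couplings, Bravyi \cite{Bra15} gave a randomized approximation scheme at all temperatures. With arbitrary signs and unrestricted parameters, the ground energy problem is $\mathsf{StoqMA}$-complete already at degree three \cite{BH17}. The closest algorithms for arbitrary signs on general graphs are perturbative. Crosson and Slezak \cite{CS20} proved that path-integral Monte Carlo mixes rapidly when $\beta J\le1/(2\Delta+4)$, and expansion methods apply at sufficiently high temperature \cite{HMS20,MH21}. At zero temperature, Bravyi, DiVincenzo and Loss \cite{BDL08} treat $\Gamma\ge C\Delta J$ for a large constant $C$. Martinelli and Wouts \cite{MW12} analyzed the Monte Carlo dynamics for the ferromagnet when the graph is itself a regular tree. Table~\ref{table} compares these results with ours.

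\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
& General graphs & Large girth (this paper)\\
\hline
Partition function & $\beta J\le1/(2\Delta+4)$ \cite{CS20} & all subcritical $(J,\Gamma)$\\
Ground energy & $\Gamma/J\ge C\Delta$ \cite{BDL08} & $\Gamma/J>\Gamma_c(\Delta)$\\
Threshold hardness & $\Gamma=0$ \cite{SS14,GSV16} & all supercritical $(J,\Gamma)$\\
\hline
\end{tabular}
\caption{The transverse-field Ising model with couplings of arbitrary sign}\label{table}
\end{table}

Our first main result covers the entire subcritical phase.

\begin{thm}\label{t:alg}
Let $\Delta\ge3$ and $\beta\in(0,\infty]$, and let $(J,\Gamma)$ be subcritical. There is a constant $\girth$ such that the following holds for all $H\in\mathcal H(\Delta,\girth,J,\Gamma)$ and $\varepsilon\in(0,1)$.
\begin{enumerate}
\item If $\beta<\infty$, a classical randomized algorithm estimates $\Tr e^{-\beta H}$ within a factor $1\pm\varepsilon$.
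\item If $\beta=\infty$, a classical randomized algorithm estimates $\lambda_0(H)$ within $\pm\varepsilon$. Moreover, the spectral gap of $H$ is at least a positive constant depending only on $\Delta,J,\Gamma$.
\end{enumerate}
The algorithms succeed with probability at least $3/4$ and run in time $\mathrm{poly}(n,\|H\|_1,1/\varepsilon)$.
\end{thm}

\subsection{Hardness in the ordered phase}

Our second main result shows that Theorem~\ref{t:alg} cannot be extended past the critical curve by any choice of girth.

\begin{thm}\label{t:hard}
Let $\Delta\ge3$ and $\beta\in(0,\infty]$, and let $(J,\Gamma)$ be rational and supercritical. For every $\girth$ there is $c>0$ with the following property. Unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial-time algorithm estimates $\log\Tr e^{-\beta H}$ (if $\beta<\infty$) or $\lambda_0(H)$ (if $\beta=\infty$) within $\pm cn$ for all $H\in\mathcal H(\Delta,\girth,J,\Gamma)$. This holds even when $h_v\equiv0$ and $\Gamma_v\equiv\Gamma$.
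\end{thm}

\begin{rem}
The girth in Theorem~\ref{t:alg} depends on $\Delta,\beta,J,\Gamma$ but not on $n$. The earlier algorithms need no girth assumption, and we do not answer Question~\ref{q:main} for graphs with short cycles. The hard instances use couplings of several different strengths.
\end{rem}

\subsection{Organization of the paper}

Section~\ref{s:outline} describes the arguments and their sources, and Section~\ref{s:prelim} collects the tools. Section~\ref{s:tree} proves decay of correlations on trees. Section~\ref{s:girth} transfers it to large-girth graphs and proves Theorem~\ref{t:alg}. Section~\ref{s:hard} proves Theorem~\ref{t:hard}, and Section~\ref{s:open} lists open problems. Two routine lemmas are verified in the appendix.

\section{Proof outline}\label{s:outline}

The path integral replaces each qubit by a \emph{worldline}, a $\pm1$-valued function of imaginary time. Worldlines can take arbitrarily many values, so Weitz's reduction from graphs to trees \cite{Wei06} is not available for them. Applying that reduction to individual space-time spins does not identify the threshold either, since a tree times a time axis has many short cycles.

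\subsection{From trees to large-girth graphs: a local coupling in space-time}

Chen, Liu, Mani and Moitra \cite{CLMM23} faced the same obstacle for colorings, and our algorithm rests on their solution. They showed that it suffices to bound, at \emph{one} radius $R$ and under every pinning, the total influence of a vertex on the sphere of radius $R$ around it. A recursive coupling then controls all distances. On a graph of large girth, the estimate at radius $R$ follows from decay of correlations on trees.

We apply this idea to \emph{cells}, which are pieces of worldline of bounded duration. Since we need only one radius, we need only look inside a ball, and there the signs of the couplings can be gauged away. The potential function of \cite{CLMM23} is replaced by an inequality of Ding, Song and Sun \cite{DSS23}, which bounds influences under any pinning by correlations of the zero-field ferromagnet. This is why we reach the exact critical curve. At zero temperature the cells have unit duration, so the estimates are uniform in the length of the time axis. A version of the coupling that keeps track of distance also gives the spectral gap of $H$.

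\subsection{From infinite susceptibility to hardness}

As in \cite{Sly10,SS14}, we encode a MAX-CUT instance using one ordered gadget per vertex. Those proofs describe the phases of the gadget precisely, whereas we need only a positive magnetization. We obtain it by adapting the sharpness argument of Duminil-Copin and Tassion \cite{DT16} and the sprinkling argument of Alon, Benjamini and Stacey \cite{ABS04}. (Sharpness for the quantum model on $\mathbb Z^d$ is due to Bj\"ornberg and Grimmett \cite{BG09}.)

Gadgets interact through weakly coupled auxiliary trees, in the spirit of perturbative gadgets \cite{KKR06}. Every terminal sends the same signal to all neighboring gadgets. As a result, the free energy determines the advantage of the best cut over a random cut up to a constant factor, and even such a rough approximation is NP-hard.

\section{Preliminaries}\label{s:prelim}

\subsection{The path integral}

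Fix a length $L>0$ and a step $\eta=L/M$ with $M\ge3$ an integer. Associate to $H$ the classical Ising measure
\[
\mu(\sigma)\propto\exp\Big(\sum_{xy}\sJ_{xy}\sigma_x\sigma_y+\sum_{x=(v,t)}\eta h_v\sigma_x\Big)
\]
on the \emph{sites} $V\times(\eta\mathbb Z/L\mathbb Z)$. A \emph{space bond} joins $(u,t)$ to $(v,t)$ when $uv\in E$, and has strength $\sJ=\eta J_{uv}$. A \emph{time bond} joins $(v,t)$ to $(v,t+\eta)$, and its strength is given by $\tanh\sJ=e^{-2\eta\Gamma_v}$. We write $\int dt$ for $\eta\sum_t$. The \emph{$(J,\Gamma)$-ferromagnet} is the case $J_{uv}\equiv J$, $\Gamma_v\equiv\Gamma$, $h_v\equiv0$.

\begin{fact}[Suzuki--Trotter formula; see \cite{Bra15}]\label{f:trotter}
Let $\mathcal Z$ be the partition function of $\mu$ multiplied by $\prod_v(\frac12\sinh2\eta\Gamma_v)^{M/2}$. If $\eta\|H\|_1$ is small enough, then $|\log\mathcal Z-\log\Tr e^{-LH}|=O(L\eta^2\|H\|_1^3)$. For fixed $H$ and $L$, the correlations of $\mu$ converge as $\eta\to0$, uniformly in the times, to the imaginary-time correlations of the Gibbs state of $H$ at inverse temperature $L$.
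\end{fact}

We treat two regimes together.
\begin{itemize}
\item If $\beta<\infty$, then $L=\beta$, and a \emph{cell} is a whole worldline.
\item If $\beta=\infty$, then $L$ and $1/\eta$ are integers, and a \emph{cell} is the set of sites in $\{v\}\times[j,j+1)$ for an integer $j$.
\end{itemize}
Throughout, $\eta$ is sufficiently small and, if $\beta=\infty$, $L$ is sufficiently large. Constants may depend on $\Delta,\beta,J,\Gamma$, but never on $\eta$ or $L$. The \emph{quantum limit} means $\eta\to0$, followed by $L\to\infty$ if $\beta=\infty$. Thus $\chi_\beta$ is the supremum over $r$ of the quantum limit of $\sum_{v\in B_r}\int\av{\sigma_{o,0}\sigma_{v,t}}\,dt$ for the ferromagnet on $B_r$.

Two cells are adjacent if a bond joins them. The graph of cells has maximum degree at most $d:=\Delta+2$. The distance between two sites means the distance between their cells. A \emph{pinning} $\tau$ fixes the configuration on a set of cells. The other cells are \emph{free}, and $\mu^\tau$ is the conditional measure.

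\begin{lem}[Mixing in time]\label{l:time}
Fix a finite graph. Let all transverse fields equal $\Gamma$, and let the couplings and longitudinal fields be bounded by $\max(J,1)$ in absolute value and possibly time-dependent. There are $C,c>0$, depending on the graph, such that the following holds. If $f_i$ is bounded by $1$ and depends only on the spins at time $t_i$, then the joint cumulant of two or three such functions is at most $Ce^{-c\max_{i,j}|t_i-t_j|}$ in absolute value. Here time differences are measured around the circle.
\end{lem}

\subsection{Correlation inequalities}

Consider a finite Ising model with nonnegative bond strengths. We freely use the FKG inequality and Griffiths' inequalities. In particular, with nonnegative fields, correlations increase with the bond strengths and the fields, and $\av{\sigma_x\sigma_z}\ge\av{\sigma_x\sigma_y}\av{\sigma_y\sigma_z}$. A subscript on $\av\cdot$ specifies either a field, or a set of sites to which the zero-field model is restricted.

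\begin{thm}[\cite{DSS23}]\label{t:dss}
For any real-valued field $g$, any field $h$ with values in $[0,\infty]$, and any site $x$, we have $\av{\sigma_x}_{g+h}-\av{\sigma_x}_{g-h}\le2\av{\sigma_x}_h$.
\end{thm}

\begin{thm}[Simon--Lieb inequality \cite{Sim80,Lie80}, in the form of \cite{DT16}]\label{t:sl}
In zero field, if $x\in S$ and $z\notin S$, then
\[
\av{\sigma_x\sigma_z}\le\sum_{y\in S,\ y'\notin S}\tanh(\sJ_{yy'})\av{\sigma_x\sigma_y}_S\av{\sigma_{y'}\sigma_z}.
\]
\end{thm}

We also use the random-cluster (FK) measure \cite{Gri06}. It gives a bond configuration $\omega$ probability proportional to $2^{\#\text{clusters}}\prod_{e\text{ open}}y_e$, where $y_e=e^{2\sJ_e}-1$, and it satisfies $\PP(x\leftrightarrow z)=\av{\sigma_x\sigma_z}$. It is stochastically increasing in the weights and in the conditioning. Given all other bonds, $e$ is open with probability at least $\tanh\sJ_e$. Opening the time bonds along a path of cells, and one space bond for each spatial step, therefore shows that in the ferromagnet
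\begin{equation}\label{e:near}
\av{\sigma_x\sigma_z}\ge c^{1+\dist(x,z)}
\end{equation}
for a constant $c>0$. The next lemma is a standard form of sprinkling.

\begin{lem}\label{l:sprinkle}
Let $s>0$ and $y'_e\ge e^sy_e$ for all $e$. Let $\omega$ have the FK law with weights $y$. Independently, let $\xi$ contain each bond $e$ with probability $(1-e^{-s})\tanh\sJ_e$, independently over $e$. Then the FK measure with weights $y'$ stochastically dominates $\omega\cup\xi$.
\end{lem}

\section{Decay of correlations on trees}\label{s:tree}

Consider the $(J,\Gamma)$-ferromagnet on $\mathbb T_\Delta$ and the site $x_0=(o,0)$. Let the \emph{box} $\Lambda_R$ consist of the sites $(v,t)$ with $v\in B_R$ and, if $\beta=\infty$, with $|t|\le R$. For $x_0\in S\subseteq\Lambda_R$ define
\[
\varphi(S)=\sum_{y\in S,\ y'\notin S}\tanh(\sJ_{yy'})\av{\sigma_{x_0}\sigma_y}_S .
\]
If $\beta=\infty$, this does not depend on $L\ge2R+2$.

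\begin{lem}\label{l:iterate}
Suppose that $\varphi(S)\le\frac12$ for some $x_0\in S\subseteq\Lambda_R$, and put $r_0=2R+2$. Then the ferromagnet on any finite tree of maximum degree at most $\Delta$ satisfies the following for every site $x$ and integer $r\ge0$.
\begin{enumerate}
\item If $w\ge0$ is a function on sites with sum at most $W$ on each cell, then
\[
\sum_{z:\,\dist(x,z)\ge r}w(z)\av{\sigma_x\sigma_z}\le2Wd^{r_0}2^{-\lfloor r/r_0\rfloor}.
\]
\item If all sites at distance at least $r$ from $x$ are fixed to $+1$, then $\av{\sigma_x}\le2^{-\lfloor r/r_0\rfloor}$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed the tree in $\mathbb T_\Delta$ and translate $S$ to $x$. Intersecting the translate with the finite model can only decrease $\varphi$. The translate and its outer boundary lie at distance less than $r_0$ from $x$.

Let $f(r)$ be the maximum over $x$ of the sum in (1). Theorem~\ref{t:sl} gives $f(0)\le Wd^{r_0}+\frac12f(0)$, and $f(r)\le\frac12f(r-r_0)$ for $r\ge r_0$. This proves (1). For (2), merge the fixed sites into one site $z$, so that the magnetization at $x$ becomes $\av{\sigma_x\sigma_z}$. Then apply Theorem~\ref{t:sl} $\lfloor r/r_0\rfloor$ times.
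\end{proof}

The hypothesis of Lemma~\ref{l:iterate} characterizes the subcritical phase, uniformly in the discretization.

\begin{prop}[Finite-size criterion]\label{p:crit}
If $\chi_\beta(J,\Gamma)<\infty$, there is $R$ such that, for all small $\eta$, some $x_0\in S\subseteq\Lambda_R$ has $\varphi(S)\le\frac12$. If $\chi_\beta(J,\Gamma)=\infty$, then for every $R$ and all small $\eta$, every $x_0\in S\subseteq\Lambda_R$ has $\varphi(S)>\frac12$.
\end{prop}

\begin{proof}
Suppose $\chi_\beta<\infty$. Let $a_r$ be the quantum limit of $\sum_{v\in B_r\setminus B_{r-1}}\int\av{\sigma_{o,0}\sigma_{v,t}}\,dt$ on $B_r$. Griffiths' inequalities give $\sum_ra_r\le\chi_\beta$, so we can fix $r$ with $\Delta Ja_r<\frac14$. If $\beta<\infty$, take $S=\Lambda_r$. Then $\varphi(S)\le\frac14$ for small $\eta$.

If $\beta=\infty$, let $S$ consist of the sites $(v,t)$ with $v\in B_r$ and $|t|\le T$. Bound the correlations in $S$ by those of $B_r$ on a long circle. By Lemma~\ref{l:time} and spin-flip symmetry, the time bonds leaving $S$ contribute at most $2|B_r|Ce^{-cT}$. This is at most $\frac14$ for a large integer $T$. The space bonds contribute at most $\frac14$ for small $\eta$, as before.

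For the second claim, suppose that for a fixed $R$ there are sets with $\varphi(S)\le\frac12$ along a sequence $\eta\to0$. Lemma~\ref{l:iterate}(1) with $w\equiv\eta$ bounds $\sum_v\int\av{\sigma_{o,0}\sigma_{v,t}}\,dt$ on every ball by a constant. Hence $\chi_\beta<\infty$.
\end{proof}

\section{Sampling worldlines on large-girth graphs}\label{s:girth}

In this section $(J,\Gamma)$ is subcritical, and $\mu$ is the path integral of some $H\in\mathcal H(\Delta,\girth,J,\Gamma)$. No constant depends on $H$. For a cell $u$ and a site $x\notin u$, put
\[
w_u(x)=\min\Big\{1,\ \sum_{y\in u}|\sJ_{xy}|\Big\},
\]
and put $w_u(x)=0$ for $x\in u$. A cell has at most two time bonds leaving it, and its space bonds have bounded total strength. So there is a constant $W$ such that $\sum_xw_u(x)\le W$, and such that $w:=\sum_uw_u$ has sum at most $W$ on each cell.

\subsection{Influence decay at one radius}

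\begin{prop}\label{p:infl}
There are constants $R\ge2$ and $\girth$ such that the following holds. Let $\tau,\tau'$ be pinnings of the same cells that differ only on the cell $u$. Then
\[
\sum_{v\text{ free}:\ \dist(u,v)=R}\big\|\mu^\tau_v-\mu^{\tau'}_v\big\|_{\TV}\le\varepsilon_R:=\frac1{2(1+R\ln d)},
\]
where $\mu^\tau_v$ is the law of the configuration on the cell $v$.
\end{prop}

\begin{proof}
As in \cite{CLMM23}, we use a second radius $K\ge R+2$, and we set $\girth=2K+2$. The cells within distance $K$ of $u$ lie over a subtree of $G$. By flipping some worldlines we may assume that all bonds among these cells are nonnegative. They are then no stronger than in the $(J,\Gamma)$-ferromagnet. So Lemma~\ref{l:iterate} and Proposition~\ref{p:crit} bound their zero-field correlations, also after pinned sites are deleted.

Let $O$ be the set of free cells at distance at least $K$ from $u$. Given a configuration $\zeta$ on $O$, the remaining free sites form a ferromagnetic Ising model with fields. Replacing $\tau$ by $\tau'$ changes the field at a site $x$ by some $\delta_x$ with $\min\{|\delta_x|,2\}\le2w_u(x)$.

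\emph{Step 1: the law of $\zeta$ barely changes.} Make the changes $\delta_x$ one at a time. The change at $x$ multiplies the conditional partition function by
\[
\frac{\cosh(a_\zeta+\delta_x)}{\cosh a_\zeta},\qquad\text{where }\tanh a_\zeta=\av{\sigma_x}
\]
in the current model with boundary condition $\zeta$. The logarithm of this factor is $2w_u(x)$-Lipschitz in $a_\zeta$.

By FKG, $a_-\le a_\zeta\le a_+$, where $a_\pm$ correspond to the constant boundary conditions. Add the field $-(a_++a_-)/2$ at $x$, and apply Theorem~\ref{t:dss} with $h=\infty$ on the cells of $O$ at distance $K$. Together with Lemma~\ref{l:iterate}(2), this gives
\[
\tanh\frac{a_+-a_-}2\le m_K:=2^{-\lfloor(K-1)/r_0\rfloor}.
\]
So the logarithm of $\mu^{\tau'}_O(\zeta)/\mu^\tau_O(\zeta)$ has oscillation at most $4W\artanh m_K$. The same quantity therefore bounds $\|\mu^\tau_O-\mu^{\tau'}_O\|_{\TV}$.

\emph{Step 2: influences for a fixed $\zeta$.} Let $g,g'$ be the two fields and let $\bar g=\max(g,g')$. They agree on every cell $v$ at distance $R$ from $u$. Flipping one site $z\notin v$ changes the conditional law of $v$, given everything else, by at most $4w_v(z)$ in total variation. Couple the models with fields $g$ and $\bar g$ monotonically. It follows that their marginals on $v$ are within distance
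\[
2\sum_zw_v(z)\big(\av{\sigma_z}_{\bar g}-\av{\sigma_z}_g\big).
\]
By Theorem~\ref{t:dss} with $h=\frac12|\delta_x|\mathbf 1_x$, raising the field at $x$ by $|\delta_x|$ raises $\av{\sigma_z}$ by at most
\[
2\tanh(|\delta_x|/2)\av{\sigma_x\sigma_z}_0\le2w_u(x)\av{\sigma_x\sigma_z}_0 .
\]
The same estimates hold for $g'$ and $\bar g$. Summing over $v$ and using Lemma~\ref{l:iterate}(1), we get
\[
\sum_v\big\|\mu^{\tau,\zeta}_v-\mu^{\tau',\zeta}_v\big\|_{\TV}
\le8\sum_xw_u(x)\sum_{z:\,\dist(x,z)\ge R-2}w(z)\av{\sigma_x\sigma_z}_0\le Ce^{-cR}.
\]

Together, the two steps bound the sum in the proposition by $Ce^{-cR}+4Wd^R\artanh m_K$. Choose $R$ so that the first term is at most $\varepsilon_R/2$, and then $K$ so that the second is too.
\end{proof}

\subsection{The local coupling}

Fix $R$ and $\girth$ as in Proposition~\ref{p:infl}. A function of the configuration is \emph{$1$-Lipschitz} if changing one cell changes its value by at most $1$. Let $D_r$ be the supremum of $|\mu^\tau F-\mu^{\tau'}F|$ over all cells $u$, all pinnings $\tau,\tau'$ of the same cells that differ only on $u$, and all $1$-Lipschitz $F$ that do not depend on the cells at distance less than $r$ from $u$. Clearly $D_r$ is finite. The next proof is the coupling of \cite{CLMM23}, written in dual form and keeping track of $r$.

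\begin{prop}\label{p:couple}
For all $r\ge0$ we have $D_r\le2d^R\,2^{-\lfloor r/R\rfloor}$.
\end{prop}

\begin{proof}
Let $D_r(\ell)$ be the same supremum over the instances with exactly $\ell$ free cells at distance $R$ from $u$. If $\ell=0$, the cells at distance at least $R$ have the same law under $\tau$ and $\tau'$. Hence $D_r(0)\le d^R$, and $D_r(0)=0$ when $r\ge R$.

If $\ell\ge1$, Proposition~\ref{p:infl} gives a free cell $v$ at distance $R$ with $\|\mu^\tau_v-\mu^{\tau'}_v\|_{\TV}\le\varepsilon_R/\ell$. Summing over the configurations $a$ of $v$,
\[
\mu^\tau F-\mu^{\tau'}F=\sum_a\mu^\tau_v(a)\big(\mu^{\tau,a}F-\mu^{\tau',a}F\big)+\sum_a\big(\mu^\tau_v(a)-\mu^{\tau'}_v(a)\big)\mu^{\tau',a}F .
\]
The first sum is at most $D_r(\ell-1)$ in absolute value. The function $a\mapsto\mu^{\tau',a}F$ has oscillation at most $D_{(r-R)_+}$. Therefore
\[
D_r(\ell)\le D_r(\ell-1)+\frac{\varepsilon_R}\ell D_{(r-R)_+}.
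\]
Since $\ell\le d^R$, we have $\varepsilon_R\sum_{i\le\ell}1/i\le\frac12$. We conclude that $D_r\le d^R\mathbf 1\{r<R\}+\frac12D_{(r-R)_+}$, which implies the claim.
\end{proof}

\subsection{Rapid mixing of worldline updates}

The \emph{worldline dynamics} \cite{KRSZ08} picks a uniformly random vertex of $G$ and resamples its worldline given all the others. This conditional law is an Ising model on a cycle, so a step takes polynomial time. To bound the relaxation time we reduce to small components, following the scheme of \cite{CLV21,CF25}.

\begin{prop}\label{p:gap}
The worldline dynamics has relaxation time $O(n\lceil L\rceil)$.
\end{prop}

\begin{proof}
Write $\Var_U$ for the conditional variance given all sites outside $U$, and let $q=1/(4d^R)$. Fix a pinning $\tau$ with free set $U$. Let $P$ be the Markov chain that retains each cell of $U$ independently with probability $q$ and resamples the rest from $\mu^\tau$.

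By Proposition~\ref{p:couple}, $P$ multiplies Lipschitz constants by at most $qD_0\le\frac12$. So every nonconstant eigenfunction has eigenvalue at most $\frac12$. Since $P$ is an average of conditional expectations, this says that
\[
\Var_{\mu^\tau}F\le2\,\E_{U'}\,\mu^\tau[\Var_{U'}F],
\]
where $U'$ is the resampled set. Iterating $j$ times gives $\Var_\mu F\le2^j\E_U\mu[\Var_UF]$, where $U$ contains each cell independently with probability $p=(1-q)^j$.

The connected components $C$ of $U$ are conditionally independent, so $\mu[\Var_UF]\le\sum_C\mu[\Var_CF]$. The space bonds inside $C$ contribute to the logarithm of the density a term of oscillation at most $A|C|$, where $A$ is a constant and $|C|$ counts cells. Without these bonds, the law on $C$ is a product over the worldlines meeting $C$. Tensorization of variance and comparison of densities give
\[
\mu[\Var_CF]\le e^{A|C|}\sum_{\text{worldlines }\gamma\text{ meeting }C}\mu[\Var_{C\cap\gamma}F]
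\le e^{A|C|}\sum_{\gamma\text{ meeting }C}\mu[\Var_\gamma F].
\]
A cell lies in at most $(ed)^k$ connected sets of $k$ cells, and a worldline has at most $\lceil L\rceil$ cells. Choose the constant $j$ so that $\sum_{k\ge1}(e^{A+1}dp)^k\le1$. Then $\Var_\mu F\le2^j\lceil L\rceil\sum_\gamma\mu[\Var_\gamma F]$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:alg}]
If $\beta=\infty$, take an integer $L\ge2n/\varepsilon$. Then $-L^{-1}\log\Tr e^{-LH}$ is within $n\ln2/L\le\varepsilon/2$ of $\lambda_0(H)$. So in both regimes it suffices to approximate $\Tr e^{-LH}$. By Fact~\ref{f:trotter}, we may instead approximate $\mathcal Z$ for a polynomially small $\eta$.

The quantity $\log(1/\min_\sigma\mu(\sigma))$ is polynomially bounded, so Proposition~\ref{p:gap} yields a polynomial-time approximate sampler. Now multiply all $J_{uv}$ by a parameter that goes from $0$ to $1$ in $\lceil\Delta JLn\rceil$ equal steps. All the intermediate Hamiltonians belong to $\mathcal H(\Delta,\girth,J,\Gamma)$. The initial partition function is a product over cycles. Each successive ratio is the expectation of a variable with values in $[e^{-1},e]$, which we estimate by sampling.

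It remains to bound the gap of $H$ when $\beta=\infty$. Let $f$ be a real function on $\{\pm1\}^V$, and let $t\le L/2$ be a positive integer. Pin the $n$ cells containing time $0$ and change them one at a time. Proposition~\ref{p:couple} shows that
\[
\big|\Cov_\mu\big(f(\sigma_{\cdot,0}),f(\sigma_{\cdot,t})\big)\big|\le4n\|f\|_\infty^2D_t\le C_{n,f}\,2^{-t/R}.
\]
By the Perron--Frobenius theorem, the ground state $\psi_0$ is unique and has positive entries. Take $f=\psi_1/\psi_0$, where $\psi_1$ is a real unit eigenvector for the second eigenvalue $\lambda_1$. In the quantum limit the covariance becomes $e^{-t(\lambda_1-\lambda_0)}$. Letting $t\to\infty$ gives $\lambda_1-\lambda_0\ge(\ln2)/R$.
\end{proof}

\section{Hardness beyond the critical curve}\label{s:hard}

In this section $(J,\Gamma)$ is supercritical. Write $\mathsf p(a)=(Je^{-a},\Gamma e^a)$, and fix $s>0$ with $\chi_\beta(\mathsf p(2s))=\infty$. The FK weights at $\mathsf p(a)$ are $e^{2\eta Je^{-a}}-1$ for space bonds and $2/(e^{2\eta\Gamma e^a}-1)$ for time bonds. In both cases
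\begin{equation}\label{e:weights}
-\frac{d}{da}\log y_e\ge1 .
\end{equation}

\subsection{Large clusters on the tree}

Let $\partial\Lambda_R$ be the set of sites of $\Lambda_R$ that have a neighbor outside it. Put $\theta=1-e^{-s/2}$.

\begin{lem}\label{l:theta}
For every $R\ge1$ and all small $\eta$, the FK measure on $\Lambda_R$ at $\mathsf p(s)$ satisfies $\PP(x_0\leftrightarrow\partial\Lambda_R)\ge\theta$.
\end{lem}

\begin{proof}
We follow \cite{DT16}. Let $\mathcal A=\{x_0\leftrightarrow\partial\Lambda_R\}$ and $a\in[s,2s]$. By monotonicity in the conditioning,
\[
\Cov(\mathbf 1_{\mathcal A},\omega_e)=\PP(\omega_e=1)\PP(\omega_e=0)\big[\PP(\mathcal A\mid\omega_e=1)-\PP(\mathcal A\mid\omega_e=0)\big]
\ge\tanh(\sJ_e)\,\PP(e\text{ closed and pivotal}).
\]
Let $\mathcal S$ be the set of sites not connected to $\partial\Lambda_R$. Given $\mathcal S=S$, the bonds leaving $S$ are closed, and the bonds inside $S$ follow the FK measure on $S$. A bond $yy'$ with $y\in S$ and $y'\notin S$ is pivotal when $x_0\leftrightarrow y$ inside $S$. Using \eqref{e:weights}, we obtain
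\[
-\frac d{da}\PP(\mathcal A)\ge\sum_e\Cov(\mathbf 1_{\mathcal A},\omega_e)\ge\E\big[\varphi(\mathcal S)\mathbf 1\{x_0\in\mathcal S\}\big]\ge\frac12\big(1-\PP(\mathcal A)\big).
\]
The last step uses Proposition~\ref{p:crit} at $\mathsf p(2s)$ and the monotonicity of $\varphi$. Now integrate over $[s,2s]$.
\end{proof}

\subsection{An ordered gadget}

\begin{prop}\label{p:gadget}
For every $\girth$ there is $m>0$ with the following property. For every $b>0$ there is a graph $F$ of maximum degree at most $\Delta$ and girth at least $\girth$, with a nonempty set $A$ of vertices of degree less than $\Delta$, such that the $(J,\Gamma)$-ferromagnet on $F$ with longitudinal field $b$ on $A$ satisfies
\[
\frac1{|A|}\sum_{a\in A}\av{\sigma_{a,0}}\ge m .
\]
\end{prop}

\begin{proof}
Let $R$ be a large integer, chosen below. If $\beta<\infty$, we use the whole time circle and put $\mathcal T=\{0\}$. If $\beta=\infty$, we keep only the times in $[0,4R)$, which can only lower the magnetization, and put $\mathcal T=\{R,\dots,2R\}$. The duration $T$ of the time axis is then $O(|\mathcal T|)$, uniformly in $R$.

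\emph{The graph.} There is $\iota>0$ such that $\Delta$-regular graphs with edge expansion at least $\iota$ exist with any prescribed lower bound on the girth and arbitrarily many vertices \cite{Bol80,Bol88}. Take one with $N$ vertices and girth at least $\max(\girth,2R+2)$. Choose a maximal set of vertices at pairwise distances more than $2\rho$. It has at most $N/\rho$ elements. Delete one edge at each of them to obtain $F$, and let $A$ consist of the endpoints of the deleted edges.

Every vertex is within distance $2\rho$ of $A$ in $F$. Take $\rho=\rho(R)$ so large that at least half of the vertices have an intact $R$-ball, and that at most $\iota\theta N/64$ edges are deleted. By Menger's theorem, any two disjoint vertex sets of size at least $\theta N/32$ are joined in $F$ by $\iota\theta N/64$ edge-disjoint paths. At least half of these have bounded length. A greedy choice then yields $c_1N$ vertex-disjoint paths of length at most $\ell_1$, where $c_1$ and $\ell_1$ do not depend on $R$.

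\emph{Many large clusters.} Let $\omega$ have the FK law at $\mathsf p(s)$ on $F$ times the time axis. Call a cluster \emph{large} if it meets at least $R$ cells. Call a site of $V(F)\times\mathcal T$ \emph{rich} if its cluster is large. By Lemma~\ref{l:theta}, the expected fraction of rich sites is at least $\theta/2$. So with probability at least $\theta/4$, this fraction is at least $\theta/4$. In that case at least $\theta|\mathcal T|/8$ of the times in $\mathcal T$ are \emph{good}, meaning that they carry at least $\theta N/8$ rich sites.

Call a closed time bond a \emph{cut}. Each time bond is a cut with probability at most $2\eta\Gamma e^s$. By Markov's inequality, with probability at least $1-\theta/8$ the number of cuts plus the number of cells is at most $C_1N|\mathcal T|$, with $C_1$ independent of $R$. Fix an $\omega$ for which both events hold; such $\omega$ have total probability at least $\theta/8$. The cuts divide the cells into at most $C_1N|\mathcal T|$ connected pieces, so there are at most $C_1N|\mathcal T|/R$ large clusters.

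\emph{Sprinkling.} Let $\xi$ be as in Lemma~\ref{l:sprinkle}. By \eqref{e:weights}, the FK measure at $(J,\Gamma)$ dominates $\omega\cup\xi$. Call a red/blue coloring of the large clusters \emph{balanced} if every good time has at least $\theta N/32$ rich sites of each color.

Fix a balanced coloring. At every good time we have $c_1N$ short paths from red sites to blue sites. Lift each path to the cells containing that time. All the lifted paths are disjoint, and at least half of them contain at most $16C_1/(c_1\theta)$ cuts. Such a path joins red to blue if $\xi$ contains all of its cuts, and one space bond for each of its steps. These events are independent, and their probabilities are bounded below independently of $R$ and $\eta$. So red and blue stay disconnected in $\omega\cup\xi$ with probability at most $e^{-c_2N|\mathcal T|}$, with $c_2$ independent of $R$.

There are at most $2^{C_1N|\mathcal T|/R}$ colorings. Fix $R\ge2C_1/c_2$. For large $N$, with probability at least $\frac12$, every balanced coloring has red connected to blue in $\omega\cup\xi$.

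On this event some cluster of $\omega\cup\xi$ contains more than $\nu N$ sites of $V(F)\times\mathcal T$, where $\nu=\theta^2/(300|\mathcal T|)$. Indeed, otherwise color the clusters of $\omega\cup\xi$ independently and uniformly. The number of red rich sites at a good time has variance at most $\nu N^2/4$. By Chebyshev's inequality, the coloring fails to be balanced with probability at most $256\nu|\mathcal T|/\theta^2<1$. This produces a balanced coloring with no connection from red to blue, a contradiction. We conclude that, at $(J,\Gamma)$,
\[
\sum_{x,z\in V(F)\times\mathcal T}\av{\sigma_x\sigma_z}\ge\frac\theta{16}\nu^2N^2 .
\]

\emph{Magnetization.} Let $Y\in[-1,1]$ be the average of the spins on the worldlines of $A$. Assign each vertex of $F$ to a nearest vertex of $A$. Each vertex of $A$ receives boundedly many, since $\rho$ is now fixed. By \eqref{e:near} and Griffiths' inequality, the last display implies $\av{Y^2}\ge c_3$, with $c_3>0$ independent of $N$ and $\eta$.

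The field $b$ tilts the measure by $e^{\lambda Y}$, where $\lambda=b|A|T$. Take $N$ so large that $\lambda\ge1$. By symmetry, the mean of $Y$ after tilting is
\[
\frac{\av{Y\sinh\lambda Y}}{\av{\cosh\lambda Y}}\ge\av{Y\tanh\lambda Y}\ge\tanh(\lambda)\av{Y^2}\ge\frac{c_3}2 .
\]
The first inequality holds because $Y\tanh\lambda Y$ and $\cosh\lambda Y$ both increase with $|Y|$. On the full circle, magnetizations do not depend on time. So we may take $m=c_3/2$.
\end{proof}

\subsection{The reduction}

For a loopless multigraph $I=(V_I,E_I)$ without isolated vertices, define
\[
\gain(I)=\max_{x\in\{\pm1\}^{V_I}}\Big(-\frac1{|E_I|}\sum_{ij\in E_I}x_ix_j\Big).
\]
The maximum cut contains a fraction $(1+\gain(I))/2$ of the edges. By multilinearity, the maximum is the same over $[-1,1]^{V_I}$.

\begin{thm}[\cite{KO09,KMS23,CST01,Tre01}]\label{t:gain}
For every $B>1$ there are $\gamma>0$ and $D$ such that, for $I$ of maximum degree at most $D$, it is NP-hard under randomized reductions to distinguish $\gain(I)\ge B\gamma$ from $\gain(I)\le\gamma$.
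\end{thm}

Indeed, the 2-to-2 theorem \cite{KMS23} and the reduction of \cite{KO09} show that it is NP-hard to distinguish cut value $\frac12+\Omega(\epsilon)$ from $\frac12+O(\epsilon/\log(1/\epsilon))$, for every small $\epsilon>0$. Weights can be removed \cite{CST01} and degrees bounded \cite{Tre01} at an arbitrarily small additive loss.

\begin{proof}[Proof of Theorem~\ref{t:hard}]
Take $m$ from Proposition~\ref{p:gadget}, and then $\gamma,D$ from Theorem~\ref{t:gain} with $B=32/m^2$. Let $Q$ be a complete binary tree with at least $\max(D,2)$ leaves, with a path of length $\girth$ attached to every leaf. Call the far ends of these paths \emph{ports}. We will choose small positive rationals $\alpha$, $\kappa$ and $b$, in this order. Let $(F,A)$ be the gadget for $b$, and let $k=|A|$.

\emph{The instance.} Form $F^+$ from $F$ by joining every $a\in A$ to the root of its own copy of $Q$. These joining edges have coupling $\alpha$, and all other edges of $F^+$ have coupling $J$. Given $I$, take a copy $F^+_i$ for each $i\in V_I$, with trees $Q_{i,a}$. For each $ij\in E_I$ and each $a\in A$, join an unused port of $Q_{i,a}$ to an unused port of $Q_{j,a}$ by a \emph{link} with coupling $-\kappa$. With $\Gamma_v\equiv\Gamma$ and $h_v\equiv0$, the resulting Hamiltonian lies in $\mathcal H(\Delta,\girth,J,\Gamma)$.

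Let $\mu_0$ and $\mathcal Z_0$ be the measure and the partition function without the links. Then
\[
\Psi:=\frac1{Lk|E_I|}\log\frac{\mathcal Z}{\mathcal Z_0}=\frac1{Lk|E_I|}\log\mu_0\big[e^U\big],
\qquad U=-\kappa\sum_{\text{links }pp'}\int\sigma_{p,t}\sigma_{p',t}\,dt .
\]

\emph{The signal at the ports.} Under $\mu_0$, condition on all the copies of $F$. The trees $Q_{i,a}$ become independent, each with the time-dependent field $\alpha\sigma_{a,t}$ at its root. By symmetry, all ports of $Q_{i,a}$ have the same conditional mean $x_{i,a}(t)$.

Let $G_Q(t)\ge0$ be the correlation between the root and a port at time difference $t$, in the ferromagnet on $Q$. Let $k_*$ be the quantum limit of $\int G_Q(t)\,dt$. It is finite by Lemma~\ref{l:time} and positive by \eqref{e:near}. Taylor's theorem, with the third cumulants bounded by Lemma~\ref{l:time}, gives
\[
x_{i,a}(t)=\alpha\int G_Q(t-t')\sigma_{a,t'}\,dt'+O(\alpha^2),
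\]
where the error depends only on $Q$ and not on the conditioning. We fix $\alpha$ so small that the following two statements hold.
\begin{enumerate}
\item[(i)] For every conditioning, $|x_{i,a}(t)|\le2\alpha k_*$.
\item[(ii)] Let $\mu_b$ be the measure on $F^+$ with field $b$ on $A$, and let $m_a$ be the magnetization under $\mu_b$ of a port attached to $a$. Then $\frac1k\sum_am_a\ge\alpha k_*m/2$.
\end{enumerate}
For (ii) we used Proposition~\ref{p:gadget}, which remains valid on $F^+$ by Griffiths' inequalities. The choice of $\alpha$ does not depend on $b$ or $F$.

\emph{Upper bound.} Keep the conditioning. The conditional mean of $U$ is
\[
-\kappa\sum_{a\in A}\int\sum_{ij\in E_I}x_{i,a}(t)x_{j,a}(t)\,dt\le\kappa\,(2\alpha k_*)^2\,Lk|E_I|\gain(I),
\]
by (i) and the definition of the gain. Let $U_e$ be the contribution of the link $e$ to $U$, minus its conditional mean. Partition the links into $2D$ classes so that links in the same class touch disjoint trees. H\"older's inequality and independence give
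\[
\log\E\,e^{\sum_eU_e}\le\frac1{2D}\sum_e\log\E\,e^{2DU_e}.
\]
For $2D\kappa\le1$, Lemma~\ref{l:time} applied to two linked copies of $Q$ bounds the variance of $U_e$ by $O(\kappa^2L)$ under every tilt $e^{\lambda U_e}$ with $0\le\lambda\le2D$. So each logarithm on the right is $O(\kappa^2L)$. Averaging over the conditioning yields
\begin{equation}\label{e:upper}
\Psi\le4\kappa\alpha^2k_*^2\gain(I)+C\kappa^2,
\end{equation}
where $C$ does not depend on $b$, $F$ or $I$.

\emph{Lower bound.} Let $x\in\{\pm1\}^{V_I}$ attain the gain. Let $\pi$ be the product measure that has law $\mu_{x_ib}$ on $F^+_i$. Each factor has relative entropy at most $bkL$ with respect to the zero-field measure. Moreover, by (ii) and the Cauchy--Schwarz inequality,
\[
\pi[U]=\kappa L|E_I|\gain(I)\sum_am_a^2\ge\kappa Lk|E_I|\gain(I)\,(\alpha k_*m/2)^2 .
\]
The Gibbs variational principle and $|V_I|\le2|E_I|$ now give
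\begin{equation}\label{e:lower}
\Psi\ge\tfrac14\kappa\alpha^2k_*^2m^2\gain(I)-2b .
\end{equation}

\emph{Conclusion.} Put $\delta=\kappa\alpha^2k_*^2\gamma$. Choose $\kappa\le\min(J,1/(2D))$ with $C\kappa^2\le\delta$, and then $b\le\delta/2$. By \eqref{e:upper} and \eqref{e:lower},
\[
\gain(I)\le\gamma\ \Longrightarrow\ \Psi\le5\delta,\qquad\qquad\gain(I)\ge B\gamma\ \Longrightarrow\ \Psi\ge7\delta .
\]
Both bounds pass to the quantum limit. There $L^{-1}\log\mathcal Z$ becomes $\beta^{-1}\log\Tr e^{-\beta H}$ if $\beta<\infty$, and $-\lambda_0(H)$ if $\beta=\infty$. The corresponding quantity for $\mathcal Z_0$ is $|V_I|$ times a constant. Since $n=O(|E_I|)$, an estimate within $cn$, for a small constant $c$, distinguishes the two cases. This would give $\mathsf{NP}\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}=\mathsf{RP}$.
\end{proof}

\section{Conclusion and open problems}\label{s:open}

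On graphs of large constant girth, the critical curve of the quantum Ising model on the tree separates efficient classical simulation from NP-hardness, down to zero temperature. The main remaining question is whether the girth assumption in Theorem~\ref{t:alg} can be removed. For colorings of large-degree graphs, girth five is now known to suffice \cite{CL26}. Here, short frustrated cycles obstruct our use of Theorem~\ref{t:dss}.

It would also be interesting to make the algorithm deterministic, to treat the critical curve itself, and to decide whether the ground energy problem is $\mathsf{StoqMA}$-hard for every $\Gamma/J<\Gamma_c(\Delta)$.

\appendix
\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma~\ref{l:time}]
If $\beta<\infty$, time differences are bounded and there is nothing to prove. Let $\beta=\infty$. The product of the transfer matrices over one unit of time is, entry by entry, within a constant factor of $e^{\Gamma\sum_vX_v}$. This matrix has positive entries. By Birkhoff's theorem, each such product contracts Hilbert's projective metric by a fixed factor less than $1$.

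Hence the law of the spins at time $t$, given all spins outside $(t-r,t+r)$, varies with the conditioning by at most $Ce^{-cr}$ in total variation. This bounds the covariance of a function at time $t$ with any bounded function of the times at distance at least $r$ from $t$, which proves the claim for two functions.

Among three times, one is at distance at least half the diameter from both of the others. Call it $t_1$. The third cumulant equals $\Cov\big(f_1,(f_2-\E f_2)(f_3-\E f_3)\big)$, so the same bound applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sprinkle}]
We construct $\omega$, $\xi$ and a sample $\omega'$ with weights $y'$ one bond at a time, maintaining $\omega'\supseteq\omega\cup\xi$. Let $\pi$ and $\pi'$ be the probabilities that the next bond $e$ is open in $\omega$ and in $\omega'$, given their respective pasts. Put $t=\tanh\sJ_e$, so that $\pi\ge t$.

Opening more of the past bonds, or raising the weights of other bonds, can only increase the odds that $e$ is open. Raising $y_e$ to $y'_e$ multiplies these odds by at least $e^s$. Therefore
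\[
1-\pi'\le\frac{1-\pi}{1+(e^s-1)\pi}\le\frac{1-\pi}{1+(e^s-1)t}\le(1-\pi)\big(1-(1-e^{-s})t\big).
\]
The right side is the probability that $e$ lies in neither $\omega$ nor $\xi$. So the coupling extends to $e$.
\end{proof}

\end{document}
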